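\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\bI}{\mathbf I}

\begin{document}

\title[Multi-parameter local smoothing]{Wave envelope estimates and multi-parameter local smoothing for curves in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to the endpoint, the $L^p$--$L^q$ Sobolev regularity of averages over any $(k+1)$-parameter family of plane curves with cinematic curvature. The maximal gain of $k/p-\eps$ derivatives on $L^p$ holds exactly when $p\ge k(k+1)/2+1$; it was known for $p\ge k(k+1)$. We also prove the corresponding $L^p$ theorem for Fourier integral operators. In particular, the local smoothing problem of Lee--Lee--Oh for ellipses is settled up to the endpoint.
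\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Multi-parameter local smoothing problems}
Let $k\ge2$, let $F(u,s)$ be a smooth real function of $(u,s)\in\R^{k+1}\times\R$, and let $\chi\in C_c^\infty(\R^{k+1}\times\R)$. The averages of a function on $\R^2$ over the graphs of the functions $F(u,\cdot)$ are
\begin{equation}
\A f(u)=\int f(s,F(u,s))\,\chi(u,s)\,ds .
\end{equation}
The family has \emph{cinematic curvature of order $k$} if
\begin{equation}\label{CC}
\det\big(\nabla_uF,\ \nabla_u\partial_sF,\ \dots,\ \nabla_u\partial_s^kF\big)\ne0\quad\text{on }\operatorname{supp}\chi .
\end{equation}
Thus a curve of the family is locally determined by its $k$-jet at a point. Circles are an example with $k=2$, and ellipses are an example with $k=4$. For $k=2$ the condition goes back to Sogge \cite{So}. The general form is due to Zahl \cite{Za} and Chen--Guo--Yang \cite{CGY}.

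A function concentrated near one curve shows that $\A$ gains at most $k/p$ derivatives on $L^p$. The local smoothing problem asks when this gain is reached.

\begin{problem}[Local smoothing for families of curves]\label{P1}
Assume \eqref{CC}. For which $p$ does $\A$ map $L^p(\R^2)$ to the Sobolev space $L^p_\alpha(\R^{k+1})$ for all $\alpha<k/p$? What is the best $\alpha$ for the other values of $p$?
\end{problem}

The question was raised by Lee, Lee and Oh \cite{LLO} for ellipses, in terms of the associated propagators. For $t\in(0,\infty)^2$ put $|\xi|_t=(t_1^2\xi_1^2+t_2^2\xi_2^2)^{1/2}$, and let $R_\theta$ be the rotation by $\theta\in[0,2\pi]$. For a nonzero $a\in C_c^\infty(\R^2\times(0,\infty)^2)$ define
\begin{align*}
\mathcal Uf(x,t)&=a(x,t)\int e^{i(x\cdot\xi+|\xi|_t)}\hat f(\xi)\,d\xi,\\
\mathcal Vf(x,t,\theta)&=a(x,t)\int e^{i(x\cdot\xi+|R_\theta\xi|_t)}\hat f(\xi)\,d\xi .
\end{align*}
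For $\mathcal V$ one assumes that $t_1\ne t_2$ on $\operatorname{supp}a$, because rotations do not move a circle. It is proved in \cite{LLO} that $\mathcal U:L^p_\alpha\to L^p$ for $\alpha>\frac12-\frac3p$ when $p\ge12$, and that $\mathcal V:L^p_\alpha\to L^p$ for $\alpha>\frac12-\frac4p$ when $p\ge20$. These orders cannot be lowered.

\begin{problem}[Local smoothing for ellipses {\cite[\S1 and \S2.3]{LLO}}]\label{P2}
Find the optimal ranges of $p$ in these two estimates, and the optimal orders for smaller $p$.
\end{problem}

\subsection{Main results}
We solve both problems, apart from the endpoint value of $\alpha$. Put
\[
p_k=\frac{k(k+1)}2+1,\qquad \alpha_k(p,q)=\min\{d_1,\dots,d_k,d_\infty\},
\]
where
\[
d_j=\frac1j\Big(1-\frac1p\Big)+\frac{j+1}{2q}-\frac1p,\qquad d_\infty=\frac{k+1}q-\frac1p .
\]

\begin{theorem}[Local smoothing for families of curves]\label{T1}
Assume \eqref{CC} and $\chi\not\equiv0$, and let $1<p\le q<\infty$. Then $\A:L^p(\R^2)\to L^q_\alpha(\R^{k+1})$ is bounded if $\alpha<\alpha_k(p,q)$ and unbounded if $\alpha>\alpha_k(p,q)$. In particular,
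\[
\|\A f\|_{L^p_\alpha(\R^{k+1})}\le C_\alpha\|f\|_{L^p(\R^2)}
\]
holds for all $\alpha<k/p$ if and only if $p\ge p_k$.
\end{theorem}

Next consider a Fourier integral operator (FIO)
\[
\mathcal Ff(u)=\int_{\R^2}e^{i\phi(u,\xi)}a(u,\xi)\hat f(\xi)\,d\xi,\qquad u\in\R^{k+1}.
\]
Here $\phi$ is real, smooth for $\xi\neq0$ and homogeneous of degree one in $\xi$. The symbol $a$ has order zero, is compactly supported in $u$ and vanishes near $\xi=0$. We say that $\mathcal F$ has cinematic curvature of order $k$ if the determinant in \eqref{CC}, formed with $\phi(u,(\cos s,\sin s))$, does not vanish on the closed conic support of $a$.

\begin{theorem}[Local smoothing for FIOs]\label{T2}
Suppose that $\mathcal F$ has cinematic curvature of order $k$, and let $2\le p<\infty$. Then
\[
\|\mathcal Ff\|_{L^p(\R^{k+1})}\le C_\alpha\|f\|_{L^p_\alpha(\R^2)}\qquad\text{for }\alpha>\tfrac12-\alpha_k(p,p).
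\]
If for large $\xi$ the symbol is homogeneous of degree zero and not identically zero, the estimate fails for $\alpha<\frac12-\alpha_k(p,p)$.
\end{theorem}

Theorem \ref{T2} applies to $\mathcal V$. The curvature of $\mathcal U$ vanishes along the coordinate axes, but our bounds are uniform enough to cover it as well.

\begin{corollary}[Local smoothing for ellipses]\label{C1}
Let $2\le p<\infty$. Each of $\mathcal U$ and $\mathcal V$ is bounded from $L^p_\alpha$ to $L^p$ if $\alpha>\alpha_*$ and unbounded if $\alpha<\alpha_*$, where
\begin{align*}
\alpha_*&=\max\Big\{0,\ \frac14-\frac1p,\ \frac12-\frac3p\Big\}&&\text{for }\mathcal U,\\
\alpha_*&=\max\Big\{0,\ \frac16-\frac2{3p},\ \frac14-\frac5{4p},\ \frac12-\frac4p\Big\}&&\text{for }\mathcal V.
\end{align*}
Hence the optimal ranges in Problem \ref{P2} are $p\ge8$ and $p\ge11$.
\end{corollary}

\begin{remark}
A remark in \S2.3 of the arXiv version of \cite{LLO} says that the example giving $\alpha\ge\frac14-\frac1p$ for $\mathcal U$ gives the same bound for $\mathcal V$. It does not. At frequency $\lambda$, the ellipses that follow the circular arc of that example have $\theta$ in a set of measure $O(\lambda^{-1/4})$, and the resulting bound is $\alpha\ge\frac14-\frac5{4p}$.
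\end{remark}

We now describe the earlier work. For $k=2$ the subject begins with Sogge \cite{So} and Mockenhaupt--Seeger--Sogge \cite{MSS}. Beltran, Hickman and Sogge \cite{BHS} obtained the sharp gain for $p\ge6$ from a variable coefficient decoupling inequality. The critical exponent $p_2=4$ was reached by Guth, Wang and Zhang \cite{GWZ} for the Euclidean wave equation, and by Gao, Liu, Miao and Xi \cite{GLMX} for general FIOs. So our theorems are new for $k\ge3$.

In that range, the first sharp gains were those of \cite{LLO} quoted above. Chen, Guo and Yang \cite{CGY} proved the gain $k/p-\eps$ for every $k$ and sufficiently large $p$, which verified a conjecture of Zahl \cite{Za}. The widest range known to us for general families is $p\ge k(k+1)$; see Chang--Chen--Guo--Shen--Yang--Zahl \cite[Theorem 2.1]{CCGSYZ}. The number $k(k+1)$ is the critical exponent in the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}. The number $p_k$ is critical in Drury's restriction theorem \cite{Dr}, and in the square function estimate for the moment curve, due to Maldague \cite{Ma} for $k=3$ and to Guth and Maldague \cite{GM} in general. A different problem, local smoothing for the dilates of one curve in $\R^n$, was solved by Gan, Maldague and Oh \cite{GMO}.

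\subsection{Strategy of Proof}
The scheme of the proof comes from Gao--Liu--Miao--Xi \cite{GLMX}, who built on \cite{GWZ}. Their idea is to carry a sum of local $L^2$ masses over curved wave envelopes through an induction on scales. The sum is improved by a translation invariant estimate at small scales and by a Kakeya-type estimate at large scales. A change of variables that straightens an envelope links the scales. We keep these three moves, and we also use the device from \cite{GWZ} of cutting the cone into thin slices. For $k\ge3$ there are three new points.

First, the Kakeya-type estimate lives in $L^{p/2}$. For $p=4$ it follows from Plancherel's theorem, which is no longer available. We derive it from decoupling, by iterating an inequality in which the multiplicity appears as a weight. This is inspired by the refined decoupling of Guth--Iosevich--Ou--Wang \cite{GIOW}. A related high-low analysis for the fixed cone appears in \cite{GM}.

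Second, each step changes the scales by a bounded factor only. The curves solve an ordinary differential equation, so on a short interval two of them differ by almost a polynomial of degree $k$. Both the small scale step and the Kakeya step can therefore be proved for polynomials. We measure the mass of an envelope in a negative Sobolev norm, and then this approximation produces no error terms.

Third, the envelopes at which the iteration stops still overlap heavily. At that stage the curves cannot be distinguished from polynomials of degree $k-1$, and we continue by induction on $k$.

Section \ref{S2} states the main estimate, and Section \ref{S3} reduces it to four lemmas. Section \ref{S4} gives the basic properties of the mass of an envelope. The lemmas are proved in Sections \ref{S5}--\ref{S7}. The Appendix completes the proofs of Theorems \ref{T1} and \ref{T2} and Corollary \ref{C1}.

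\subsection{Notation}
We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ for $X\lesssim Y\lesssim X$. Constants may depend on $k$, on exponents, on fixed cutoffs and on the number $B$ in Definition \ref{family}. Dependence on the large parameters $K$ and $H$ below is always shown by a subscript. A dyadic number is an integer power of $2$.

For an interval $I$, $cI$ is the open concentric interval of length $c|I|$, and $I_0=(-1,1)$. For $\sigma>0$ let
\[
\bI_\sigma=\{(\sigma(i-1),\sigma(i+1)):i\in\mathbb Z\}.
\]
We fix a partition of unity $\{\chi_I\}_{I\in\bI_\sigma}$ with $\chi_I\in C_c^\infty(I)$, $0\le\chi_I\le1$ and $|\chi_I'|\lesssim\sigma^{-1}$. The $k$-jet of a function $\Gamma$ is $j_s\Gamma=(\Gamma(s),\Gamma'(s),\dots,\Gamma^{(k)}(s))$.

\section{Setup and Main Estimates}\label{S2}

To treat frequency $\lambda\ge1$, we stretch the vertical variable by $\lambda$. We say that $h(s,y)\in L^2(\R^2)$ has \emph{unit frequency} if its Fourier transform in $y$ is supported in $\{1/2\le|\eta|\le2\}$. Then $h(s,\cdot)=\vartheta*h(s,\cdot)$ for a fixed real even Schwartz function $\vartheta$. In particular the restriction of $h$ to any continuous graph belongs to $L^2(ds)$.

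\subsection{Quantitative conditions}
Fix $B\ge1$.

\begin{definition}\label{family}
A $(k,\lambda)$-family is the set $\cC$ of all solutions $\Gamma:\R\to\R$ of an equation $\Gamma^{(k+1)}(s)=\Phi(s,j_s\Gamma)$, where $\Phi$ is continuous and
\[
|\Phi(s,0)|\le B\lambda,\qquad|\Phi(s,z)-\Phi(s,z')|\le B|z-z'| .
\]
We put $|\Gamma|=|j_0\Gamma|$, and $d\Gamma$ is Lebesgue measure in the coordinates $j_0\Gamma$.
\end{definition}

The space $\cP_k$ of real polynomials of degree at most $k$ is the case $\Phi=0$. By Gronwall's inequality, for $|s|\le5$,
\begin{equation}\label{gron}
|j_s\Gamma_1-j_s\Gamma_2|\approx|j_0\Gamma_1-j_0\Gamma_2|,\qquad\lambda+|j_s\Gamma|\approx\lambda+|\Gamma| .
\end{equation}
In particular $d\Gamma$ is comparable to Lebesgue measure in the coordinates $j_s\Gamma$.

\subsection{Envelopes and their energy}
For an open interval $I$ and $\beta>0$ put
\[
\|g\|_{I,\beta}=\sup\Big\{\Big|\int g\bar\varphi\Big|:\ \varphi\in C_c^\infty(I),\ \int|\varphi|^2+\beta^{-2}|\varphi'|^2\le1\Big\}.
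\]
Thus $\|g\|_{\R,\beta}^2\approx\int|\hat g(\xi)|^2(1+\xi^2/\beta^2)^{-1}d\xi$. For $h$ of unit frequency, $\Gamma\in C^1(\R)$ and $\rho\ge1$, define the \emph{energy} and its normalized version by
\begin{align*}
E(I,\Gamma;\rho,\beta)&=\int_\R\big\|h(\cdot,\Gamma(\cdot)+y)\big\|_{I,\beta}^2\,(1+|y|/\rho)^{-4}\,dy,\\
e(I,\Gamma;\rho,\beta)&=(\rho\beta)^{-1}E(I,\Gamma;\rho,\beta).
\end{align*}
Informally, $E$ is the $L^2$ mass of the wave packets of $h$ that lie over $I$, within distance $\rho$ of the graph of $\Gamma$, and have slope within $\beta$ of $\Gamma'$. This region of phase space is our envelope. By duality,
\begin{equation}\label{dual}
E(I,\Gamma;\rho,\beta)^{1/2}=\sup_\varphi\Big|\iint h(s,\Gamma(s)+y)\,\overline{\varphi(s,y)}\,ds\,dy\Big| ,
\end{equation}
where $\varphi(\cdot,y)\in H_0^1(I)$ and
\begin{equation}\label{test}
\iint\big(|\varphi|^2+\beta^{-2}|\partial_s\varphi|^2\big)(1+|y|/\rho)^4\,ds\,dy\le1 .
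\end{equation}
The \emph{density} of $h$ is defined by
\[
W_\lambda(h)^2=\sup\Big\{\frac{E(J,\ell;\lambda\tau^2,\lambda\tau)}{\lambda\tau^3}:\ \lambda^{-1/2}\le\tau\le1,\ J\in\bI_\tau,\ \ell\in\cP_1\Big\}.
\]
Since $\|g\|_{J,\beta}\le\|g\|_{L^2(J)}$, we have $W_\lambda(h)\lesssim\|h\|_\infty$.

\subsection{Main Estimates}
Bounds in terms of an $L^2$ norm and a wave packet density were used for the wave equation in \cite{GHLW}. Our main estimate has this form.

\begin{theorem}\label{main}
Let $k\ge2$, $p_k\le p<\infty$ and $\eps>0$. Let $\cC$ be a $(k,\lambda)$-family, and let $h$ have unit frequency and be supported in $\{|s|\le1\}$. Then
\[
\int_{\{\Gamma\in\cC:\,|\Gamma|\le B\lambda\}}\Big|\int h(s,\Gamma(s))\,ds\Big|^p\,d\Gamma\le C\lambda^\eps\,\|h\|_2^2\;W_\lambda(h)^{p-2},
\]
where $C$ depends only on $k,p,\eps$ and $B$.
\end{theorem}

We first deduce the critical case of Theorem \ref{T1}. Let $f_\lambda$ be a smooth Littlewood--Paley piece of $f$ in the second variable, with $\lambda/2\le|\eta|\le2\lambda$, and put $\A_\lambda f=\A f_\lambda$.

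\begin{corollary}\label{crit}
Under \eqref{CC}, $\|\A_\lambda\|_{L^p\to L^p}\lesssim\lambda^{-k/p+\eps}$ for $p=p_k$.
\end{corollary}

\begin{proof}[Theorem \ref{main} implies Corollary \ref{crit}]
By a partition of unity and a translation, we may assume that $\chi$ is supported in a small neighborhood of $(u_0,0)$. Expanding $\chi$ in a Fourier series in $s$ and absorbing the exponentials into $f$, we may take $\chi(u,s)=\chi_1(u)\chi_2(s)$.

By \eqref{CC} and the inverse function theorem there is $\Phi_0\in C_c^\infty(\R^{k+2})$ with $\partial_s^{k+1}F=\Phi_0(s,j_sF(u,\cdot))$ near $(u_0,0)$. So $\lambda F(u,\cdot)$ agrees near $0$ with a member $\Gamma_u$ of the $(k,\lambda)$-family given by $\Phi(s,z)=\lambda\Phi_0(s,z/\lambda)$. The map $u\mapsto\Gamma_u$ is injective, $|\Gamma_u|\lesssim\lambda$, and $d\Gamma\approx\lambda^{k+1}du$. Theorem \ref{main} with $h(s,y)=\chi_2(s)f_\lambda(s,y/\lambda)$ gives
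\[
\lambda^{k+1}\|\A_\lambda f\|_p^p\lesssim\lambda^{1+\eps}\|f\|_2^2\|f\|_\infty^{p-2}.
\]
This is the claim when $f$ is an indicator function. The operator has norm $\lambda^{O(1)}$ on $L^1$ and $L^\infty$. Interpolating with these bounds, we obtain the strong type estimate at the cost of another factor $\lambda^\eps$.
\end{proof}

\section{Outline of the Proof}\label{S3}

Let $k_0$ be the order for which Theorem \ref{main} is to be proved. Let $K$ be a large dyadic number and put
\[
R=K^{k_0+1},\qquad L=(KR)^{k_0}.
\]
In this section and in Sections \ref{S5}--\ref{S7} we have $2\le k\le k_0$ and $r=p_k/2$. We call $h$ \emph{thin} if it has unit frequency and its frequencies in $y$ lie in an interval of length $1/L$.

The first two lemmas concern the family $\cP_k$. They hold for any $\delta>0$ and $N\ge1$, provided that $K$ is large in terms of $\delta$, $N$ and $k_0$.

\begin{lemma}[Small scale estimate]\label{small}
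If $h$ is thin, $1\le\beta\le R$ and $\rho\ge1$, then
\[
\int_{|P|\le L}e(I_0,\beta P;\rho,\beta)^r\,dP\le K^\delta\int_{\cP_k}e(2I_0,\beta P;\rho,K\beta)^r\,(1+|P|/L)^{-N}dP .
\]
\end{lemma}

For a dyadic $a_0\ge1$, let $\Pi(a_0)$ be the set of pairs $(a,b)$ of dyadic numbers with $a_0\le a\le\max(a_0,K)$ and $1\le b\le K$. It has $O(\log^2K)$ elements. Put
\[
\tau(a,b)=\begin{cases}1/K,&b<K,\\ \min(a/K,1),&b=K.\end{cases}
\]
For dyadic $\tau\le1$, let $\cD_\tau$ be the partition of $[-2,2)$ into half-open intervals of length $\tau$.

\begin{lemma}[Kakeya-type estimate]\label{kakeya}
If $h$ has unit frequency and $\beta,\rho$ are dyadic with $R\le\beta\le\rho$, then
\begin{multline*}
\int_{|P|\le R}e(I_0,\beta P;\rho,\beta)^r\,dP\\
\le K^\delta\sum_{(a,b)\in\Pi(\rho/\beta)}\ \sum_{J\in\cD_{\tau(a,b)}}\int_{\cP_k}e(3J,\beta P;a\beta,b\beta)^r\,(1+|P|/R)^{-N}dP .
\end{multline*}
\end{lemma}

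A \emph{state} is a triple $\mathbf z=(\sigma,\rho,\beta)$ of dyadic numbers with
\[
\sigma\le1/L,\qquad\rho\ge L,\qquad1\le\beta\sigma\le\rho .
\]
Put $\Delta_k(\mathbf z)=\beta\sigma^{1-k}$. This number is at least $1$. It is the accuracy with which an envelope of this shape determines the $k$-th derivative of a curve. Let $N_1=0$ and $N_k=N_{k-1}+3p_k+2$. For a $(k,\lambda)$-family $\cC$ define
\[
S_\cC(\mathbf z)=\sum_{I\in\bI_\sigma}\int_\cC e(I,\Gamma;\rho,\beta)^{p_k/2}\,(1+|\Gamma|/\lambda)^{-N_k}\,d\Gamma .
\]
We also use this definition for $k=1$, with $\cC=\cP_1$ and $p_1=2$. In the next two lemmas $h$ is thin and supported in $\{|s|\le1\}$.

\begin{lemma}[Rescaling]\label{resc}
Let $\eps>0$ and let $K$ be large in terms of $\eps$, $k_0$ and $B$. If $\Delta_k(\mathbf z)\le\lambda/L$, there is a state $\mathbf z'$ with
\[
K\le\frac{\Delta_k(\mathbf z')}{\Delta_k(\mathbf z)}\le K^k\qquad\text{and}\qquad S_\cC(\mathbf z)\le K^\eps S_\cC(\mathbf z').
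\]
\end{lemma}

\begin{lemma}[Reduction of order]\label{order}
If $\lambda/L\le\Delta_k(\mathbf z)\le\lambda$, then
\[
S_\cC(\mathbf z)\lesssim_KW_\lambda(h)^k\,S_{\cP_{k-1}}(\mathbf z).
\]
Moreover, $S_{\cP_1}(\mathbf z)\lesssim\|h\|_2^2$ for every state $\mathbf z$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} via the lemmas]
Lemma \ref{basic}(d) and Lemma \ref{dens} below, with all scales equal to $1$, give
\[
\Big|\int h(s,\Gamma(s))\,ds\Big|\lesssim\min\{W_\lambda(h),\|h\|_2\}\qquad\text{for }|\Gamma|\le B\lambda .
\]
So it suffices to treat $p=p_{k_0}$ and large $\lambda$. Fix $K$ as in Lemma \ref{resc} and assume $\lambda\ge L^{k_0}$.

A smooth partition of unity in $\eta$ splits $h$ into $O(L)$ thin functions. Each is the convolution of $h$ in $y$ with a Schwartz function. By \eqref{dual}, its energies are $\lesssim_K$ those of $h$. We may therefore assume that $h$ is thin. By Lemma \ref{basic}(d), the integral in Theorem \ref{main} is $\lesssim_KS_\cC(\mathbf z_0)$, where $\mathbf z_0=(1/L,L,L)$. Note that $\Delta_{k_0}(\mathbf z_0)=L^{k_0}\le\lambda$.

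Consider any $(k,\lambda)$-family $\cC$ and any state $\mathbf z$ with $\Delta_k(\mathbf z)\le\lambda$. Apply Lemma \ref{resc} as long as $\Delta_k\le\lambda/L$. Since $K^k\le L$, we stop at a state $\mathbf z'$ with $\lambda/L<\Delta_k(\mathbf z')\le\lambda$. There are at most $\log\lambda/\log K$ steps, so the total loss is at most $\lambda^\eps$. Lemma \ref{order} now gives
\[
S_\cC(\mathbf z)\lesssim_K\lambda^\eps\,W_\lambda(h)^k\,S_{\cP_{k-1}}(\mathbf z').
\]
Also $\Delta_{k-1}(\mathbf z')\le\Delta_k(\mathbf z')\le\lambda$, so the argument can be repeated for $\cP_{k-1}$ if $k\ge3$. We use it for $k=k_0,\dots,2$ and finish with the bound for $S_{\cP_1}$. Since $2+\dots+k_0=p_{k_0}-2$, we obtain
\[
S_\cC(\mathbf z_0)\lesssim_K\lambda^{k_0\eps}\,W_\lambda(h)^{p_{k_0}-2}\,\|h\|_2^2 .\qedhere
\]
\end{proof}

\section{Geometry of Envelopes}\label{S4}

In this section $h$ has unit frequency and $\rho\ge1$. We shall use the following consequence of the product rule. If $|m|+\beta^{-1}|m'|\le A$ on $I$, then
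\begin{equation}\label{mult}
\|mg\|_{I,\beta}\lesssim A\|g\|_{I,\beta}.
\end{equation}
If moreover $m\in C_c^\infty(I)$, the left side may be replaced by $\|mg\|_{\R,\beta}$.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] $E$ increases with $I$, $\rho$ and $\beta$. For $a,b\ge1$ we have $E(I,\Gamma;a\rho,b\beta)\le a^4b^2E(I,\Gamma;\rho,\beta)$.
\item[(b)] If the intervals $J\subset I$ have bounded overlap, then $\sum_JE(J,\Gamma;\rho,\beta)\lesssim E(I,\Gamma;\rho,\beta)$.
\item[(c)] If $\tau\beta\ge1$, then $E(I,\Gamma;\rho,\beta)\lesssim\sum_JE(J,\Gamma;\rho,\beta)$, where the sum is over the $J\in\bI_\tau$ that meet $I$.
\item[(d)] If $\tau\beta\ge1$ and $J\in\bI_\tau$, then $|\int\chi_J(s)h(s,\Gamma(s))\,ds|^2\lesssim\tau E(J,\Gamma;\rho,\beta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the definition. Parts (b) and (c) hold for the squared norms $\|g\|_{I,\beta}^2$, and we integrate them in $y$. For (b), test $g$ against $\sum_Jc_J\varphi_J$, where $\varphi_J$ is a normalized test function on $J$ and $\sum|c_J|^2\le1$. For (c), write $\varphi=\sum_J\chi_J\varphi$ and use the Cauchy--Schwarz inequality and $|\chi_J'|\lesssim\beta$. For (d), use a multiple of $\chi_J(s)\vartheta(y)$ in \eqref{dual}.
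\end{proof}

The energy hardly changes when the curve moves inside the envelope.

\begin{lemma}\label{stab}
If $A\ge1$, and $|\gamma|\le A\rho$ and $|\gamma'|\le A\beta$ on $I$, then
\[
E(I,\Gamma+\gamma;\rho,\beta)\lesssim A^6E(I,\Gamma;\rho,\beta).
\]
\end{lemma}

\begin{proof}
Let $\varphi$ satisfy \eqref{test}, and put $\varphi_1(s,y)=(\vartheta*\varphi)(s,y-\gamma(s))$, with the convolution taken in $y$. Then
\[
\iint h(s,\Gamma+\gamma+y)\,\bar\varphi\,ds\,dy=\iint h(s,\Gamma+y)\,\bar\varphi_1\,ds\,dy,
\]
and
\[
\partial_s\varphi_1(s,y)=\big(\vartheta*\partial_s\varphi-\gamma'(s)\,\vartheta'*\varphi\big)(s,y-\gamma(s)).
\]
Convolution with $\vartheta$ or $\vartheta'$ is bounded on $L^2((1+|y|/\rho)^4dy)$, uniformly for $\rho\ge1$. Translation by $\gamma(s)$ changes this weight by a factor $O(A^4)$. Hence the integral in \eqref{test} is $O(A^6)$ for $\varphi_1$, and \eqref{dual} finishes the proof.
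\end{proof}

Envelopes with different slopes are almost orthogonal.

\begin{lemma}\label{orth}
Let $J=(t-\tau,t+\tau)$ and $1/\tau\le\beta\le\beta'\le\rho/\tau$. Then
\[
\int_\R E\big(J,\Gamma+z(\cdot-t);\rho,\beta\big)(1+|z|/\beta')^{-8}dz\lesssim\beta\,E(2J,\Gamma;\rho,\beta').
\]
\end{lemma}

\begin{proof}
It is enough to bound the integral over $|z|\le\beta'$. Indeed, that bound for $(2^i\rho,2^i\beta')$ and Lemma \ref{basic}(a) show that the region $|z|\approx2^i\beta'$ contributes $O(2^{-2i})$ times the right side.

Choose $\psi$ with $\psi(y)\approx(1+|y|)^{-2}$, $|\psi'|\lesssim\psi$ and $\operatorname{supp}\hat\psi\subset[-\frac14,\frac14]$. One can take the convolution of $(1+y^2)^{-1}$ with a suitable nonnegative Schwartz function. Let $\zeta\in C_c^\infty(2J)$ equal $1$ on $J$, with $|\zeta|+\tau|\zeta'|\lesssim1$, and put
\[
g(s,y)=\zeta(s)\,\psi(y/\rho)\,h(s,\Gamma(s)+y).
\]
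Then $\hat g(\xi,\eta)$ is supported where $|\eta|\approx1$. For $|z|\le\beta'$, the function $m(s)=1/\psi((y+z(s-t))/\rho)$ satisfies $|m|+\beta^{-1}|m'|\lesssim(1+|y|/\rho)^2$ on $J$. By \eqref{mult} and Plancherel's theorem,
\begin{align*}
E\big(J,\Gamma+z(\cdot-t);\rho,\beta\big)&\lesssim\int\|g(\cdot,y+z(\cdot-t))\|_{\R,\beta}^2\,dy\\
&\approx\iint\frac{|\hat g(\xi,\eta)|^2}{1+(\xi+z\eta)^2/\beta^2}\,d\xi\,d\eta .
\end{align*}
For $|\eta|\approx1$ we have
\[
\int_{|z|\le\beta'}\frac{dz}{1+(\xi+z\eta)^2/\beta^2}\lesssim\frac{\beta}{1+(\xi/\beta')^2}.
\]
So the integral over $|z|\le\beta'$ is $\lesssim\beta\int\|g(\cdot,y)\|_{\R,\beta'}^2dy$. Now apply \eqref{mult} with $m=\zeta$.
\end{proof}

Finally, the density controls curved envelopes as well as straight ones.

\begin{lemma}\label{dens}
Let $I\in\bI_\sigma$, where $\sigma\le1$, $1\le\beta\sigma\le\rho$ and $\beta\le\lambda\sigma$. If $A\ge1$ and $|\Gamma''|\le A\lambda$ on $3I$, then $E(I,\Gamma;\rho,\beta)\lesssim A^6\sigma\rho\,W_\lambda(h)^2$.
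\end{lemma}

\begin{proof}
Put $\rho_0=\beta\sigma$ and $\tau=(\rho_0/\lambda)^{1/2}$. Then $\lambda^{-1/2}\le\tau\le\sigma$ and $\beta\le\lambda\tau$. For $J\in\bI_\tau$ meeting $I$, let $\ell_J$ be the tangent line to $\Gamma$ at the center of $J$. Lemmas \ref{basic} and \ref{stab} give
\[
E(I,\Gamma;\rho_0,\beta)\lesssim A^6\sum_JE(J,\ell_J;\lambda\tau^2,\lambda\tau)\lesssim A^6\sigma\rho_0W_\lambda(h)^2 .
\]
The same bound holds for $\Gamma+c$ with $c\in\R$. Comparing the weights in $y$, we have
\[
E(I,\Gamma;\rho,\beta)\lesssim\rho_0^{-1}\int E(I,\Gamma+c;\rho_0,\beta)(1+|c|/\rho)^{-4}dc ,
\]
and the lemma follows.
\end{proof}

\section{Small Scales}\label{S5}

We use two results from the literature. Let $\mathbf m_d(s)=(s,s^2,\dots,s^d)$.

\begin{theorem}\label{cite}
Let $d\ge1$, $H\ge1$ and $\delta>0$. Let $J$ run over a boundedly overlapping family of subintervals of $[-2,2]$ of length $\approx1/H$. Let $g_J$ be Schwartz functions on $\R^d$ with $\hat g_J$ supported in the $O(H^{-d})$-neighborhood of $\mathbf m_d(J)$. Then
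\begin{align}
\Big\|\sum_Jg_J\Big\|_p&\lesssim_\delta H^\delta\Big\|\Big(\sum_J|g_J|^2\Big)^{1/2}\Big\|_p,&&2\le p\le p_d,\label{GM}\\
\Big\|\sum_Jg_J\Big\|_p&\lesssim_\delta H^\delta\Big(\sum_J\|g_J\|_p^2\Big)^{1/2},&&2\le p\le d(d+1).\label{BDG}
\end{align}
\end{theorem}

Inequality \eqref{GM} is \cite[Theorem 1]{GM}, and \eqref{BDG} is the decoupling theorem of \cite{BDG}. They are usually stated for a partition of $[0,1]$. The form above follows from the affine invariance of the moment curve, after splitting the intervals into $O(1)$ sparse subfamilies. For $d=1$ both are Plancherel's theorem.

Inequality \eqref{GM} also holds for functions with values in a separable Hilbert space. To see this, apply it to sums of finitely many coordinates with random signs, take expectations using the Khintchine--Kahane inequality, and pass to the limit.

\begin{proof}[Proof of Lemma \ref{small}]
Put $H=K\beta$, so that $H\le K^{k_0+2}$ and $1/L\le H^{-k}$. Let $\mathcal H$ be the Hilbert space with squared norm $\int\|G(\cdot,y)\|_{\R,\beta}^2(1+|y|/\rho)^{-4}dy$. For $J\in\bI_{1/H}$ meeting $I_0$ and $Q\in\cP_k$, let $g_J(Q)\in\mathcal H$ be the function
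\[
(s,y)\mapsto\chi_J(s)\,h(s,Q(s)+y).
\]
Then $g_J$ is bounded, and $E(I_0,Q;\rho,\beta)\le\|\sum_Jg_J(Q)\|_{\mathcal H}^2$.

Write $Q(s)=x_0+x_1s+\dots+x_ks^k$ and fix $x_0$. By Fourier inversion in the second variable of $h$, the Fourier transform of $g_J$ in $(x_1,\dots,x_k)$ is supported in the closure of
\[
\{\eta\,\mathbf m_k(s):\ s\in J,\ |\eta-\eta_0|\le1/L\},
\]
where $|\eta_0|\approx1$. Here we used that $h$ is thin. Let $\Psi$ be a Schwartz function on $\cP_k$ with compact Fourier support and $|\Psi|\ge1$ on the unit ball. The Fourier support of $\Psi(Q/(\beta L))g_J(Q)$ then lies within $O(1/L)$ of $\eta_0\mathbf m_k(J)$. We apply \eqref{GM} with $p=2r$, after a dilation by $\eta_0$, and integrate in $x_0$. For every $\delta'>0$ this gives
\begin{equation}\label{sq}
\int_{|Q|\le\beta L}E(I_0,Q;\rho,\beta)^r\,dQ\lesssim_{\delta'}H^{\delta'}\int\Big(\sum_J\|g_J(Q)\|_{\mathcal H}^2\Big)^r\Big(1+\frac{|Q|}{\beta L}\Big)^{-N}dQ .
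\end{equation}

If $\int_\R|\varphi|^2+\beta^{-2}|\varphi'|^2\le1$, then $\|\varphi\|_\infty^2\lesssim\beta$. Hence
\[
\int|\chi_J\varphi|^2+H^{-2}|(\chi_J\varphi)'|^2\lesssim\frac\beta H=\frac1K .
\]
It follows that $\|g_J(Q)\|_{\mathcal H}^2\lesssim K^{-1}E(J,Q;\rho,K\beta)$. By Lemma \ref{basic}(b),
\[
\sum_J\|g_J(Q)\|_{\mathcal H}^2\lesssim K^{-1}E(2I_0,Q;\rho,K\beta)=\rho\beta\;e(2I_0,Q;\rho,K\beta).
\]
Insert this in \eqref{sq}, put $Q=\beta P$ and take $\delta'=\delta/(2k_0+4)$. For large $K$ the constants are absorbed by the remaining factor $K^{\delta/2}$.
\end{proof}

\section{A Kakeya-Type Estimate}\label{S6}

Lemma \ref{kakeya} will follow from an inequality for nonnegative functions. Fix $N>k+1$ and put $\omega(P)=(1+|P|/R)^{-N}$. Let $v$ be a function on $\R$ with $v(y)\approx(1+|y|)^{-N-10}$ and $\operatorname{supp}\hat v\subset[-1,1]$, and put $v_a=a^{-1}v(\cdot/a)$.

Let $T\subset[-2,2)$ be finite, and for $t\in T$ let $\mu_t$ be a bounded nonnegative function on $\R^2$. For an interval $J$ and $P\in\cP_k$ define
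\[
\mu_t^{a,b}=\mu_t*(v_a\otimes v_b),\qquad G_J^{a,b}(P)=\sum_{t\in T\cap J}\mu_t^{a,b}\big(P(t),P'(t)\big).
\]
Throughout this section we drop the subscript $J$ when $J=[-2,2)$.

\begin{proposition}\label{pos}
Let $\delta>0$ and let $K$ be large in terms of $\delta$, $N$ and $k_0$. For every dyadic $a_0\ge1$,
\begin{equation}\label{poseq}
\int_{\cP_k}(G^{a_0,1})^r\,\omega\le K^\delta\sum_{(a,b)\in\Pi(a_0)}\ \sum_{J\in\cD_{\tau(a,b)}}\int_{\cP_k}(G_J^{a,b})^r\,\omega .
\end{equation}
\end{proposition}

\begin{proof}[Proposition \ref{pos} implies Lemma \ref{kakeya}]
Let $a_0=\rho/\beta$ and $T=R^{-1}\mathbb Z\cap[-1,1]$. Let $J_t\in\bI_{1/R}$ have center $t$, and put
\[
\ell_{t,y,z}(s)=\beta\big(y+z(s-t)\big),\qquad\mu_t(y,z)=e(J_t,\ell_{t,y,z};\rho,\beta).
\]
On $2J_t$, the difference $\beta P-\ell_{t,P(t),P'(t)}$ and its derivative are $O(\beta|P|/R)$. By Lemma \ref{stab} we may pass from one of these curves to the other at the cost of a factor $O((1+|P|/R)^6)$. The same lemma shows that $\mu_t(y,z)\approx\mu_t(y',z')$ if $|y-y'|\le a_0$ and $|z-z'|\le1$. Hence $\mu_t\lesssim\mu_t^{a_0,1}$. Since $\beta\ge R$, Lemma \ref{basic}(c) applies, and we get
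\begin{equation}\label{low}
e(I_0,\beta P;\rho,\beta)\lesssim G^{a_0,1}(P)\qquad\text{for }|P|\le R .
\end{equation}

Now let $(a,b)\in\Pi(a_0)$. Lemma \ref{orth} with $\tau=1/R$ and $\beta'=b\beta\le R\rho$ gives
\[
\int\mu_t(y,z-z')\,v_b(z')\,dz'\lesssim e(2J_t,\ell_{t,y,z};\rho,b\beta).
\]
Since $a\beta\ge\rho$, the convolution of $\rho^{-1}(1+|\cdot|/\rho)^{-4}$ with $v_{a\beta}$ is at most a constant times $(a\beta)^{-1}(1+|\cdot|/(a\beta))^{-4}$. Averaging in $y$ therefore yields
\[
\mu_t^{a,b}(y,z)\lesssim e(2J_t,\ell_{t,y,z};a\beta,b\beta).
\]
For $J\in\cD_{\tau(a,b)}$ and $t\in T\cap J$ we have $2J_t\subset3J$. Returning to the curve $\beta P$ and using Lemma \ref{basic}(b), we obtain
\begin{equation}\label{up}
G_J^{a,b}(P)\lesssim(1+|P|/R)^6\,e(3J,\beta P;a\beta,b\beta).
\end{equation}
Lemma \ref{kakeya} follows from \eqref{low}, \eqref{up} and the proposition, used with $\delta/2$ and a larger $N$.
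\end{proof}

\begin{proof}[Proof of Proposition \ref{pos}]
Put $n=r-1$. Since $k(k-1)-2n=(k-1)(k-2)/2$, we have
\begin{equation}\label{range}
2\le2n\le k(k-1).
\end{equation}
So \eqref{BDG} is available in $\R^{k-1}$ with exponent $2n$. Let $H$ be a large dyadic number, to be chosen in terms of $\delta$, $N$ and $k$. Put $\kappa=H^{-k}$ and assume $K\ge1/\kappa$. Let $Y$ be the double sum in \eqref{poseq}, and let
\[
X=\max_{(a,b)\in\Pi(a_0)}\int(G^{a,b})^r\omega<\infty .
\]
Suppose that the maximum is attained at $(a_*,b_*)$. We shall prove $X\le K^{3\delta}Y$, which suffices.

\emph{Step 1. Frequency decomposition.}
Write $(\eta,\zeta)$ for the variables dual to $(y,z)$, and put $a_1=\max(a_0,K)$. Let $\psi\in C_c^\infty((-2,2))$ equal $1$ near $[-1,1]$. Near the Fourier support of $\mu_t^{a_*,b_*}$ we have
\[
1=\psi(a_1\eta)+\sum_{a_*\le a<a_1}\big(\psi(a\eta)-\psi(2a\eta)\big),
\]
with $a$ dyadic. Cut each term of the sum smoothly into $O(1/\kappa)$ pieces, supported in intervals of length $\kappa/a$. Do the same in $\zeta$, with $b_*$ and $K$ in place of $a_*$ and $a_1$. This writes $G^{a_*,b_*}$ as a sum of $O_H(\log^2K)$ functions
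\[
g(P)=\sum_{t\in T}\nu_t\big(P(t),P'(t)\big).
\]
Each comes with a pair $(a,b)\in\Pi(a_0)$, where $a\ge a_*$ and $b\ge b_*$, and satisfies $|\nu_t|\lesssim_H\mu_t^{a,b}$. On the support of every $\hat\nu_t$:
\begin{itemize}
\item $|\eta|\lesssim1/a$ and $|\zeta|\lesssim1/b$;
\item if $a<a_1$, then $\eta=\eta_*(1+O(\kappa))$ for a fixed $\eta_*$ with $|\eta_*|\approx1/a$;
\item if $b<K$, then $\zeta=\zeta_*(1+O(\kappa))$ for a fixed $\zeta_*$ with $|\zeta_*|\approx1/b$.
\end{itemize}
Fix one such $g$, and let $g_J$ be the part of the sum with $t\in J$. Put $M_J=G_J^{a/\kappa,b/\kappa}$, so that
\begin{equation}\label{maj}
|g_J|\lesssim_HM_J\lesssim_HG_J^{a,b}.
\end{equation}
The function $M_J$ is either positive everywhere or identically zero. We omit the intervals of the second kind, and for the others we define
\[
Z_J=\int|g_J|^{2n}M_J^{1-n}\,\omega .
\]

\emph{Step 2. One subdivision.}
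Let $I\in\cD_\sigma$ with $H\tau(a,b)\le\sigma\le1$, and let $J$ run over the intervals of $\cD_{\sigma/H}$ contained in $I$. Since $M_J\le M_I$ and $n\ge1$,
\begin{equation}\label{triv}
Z_I\le H^{2n}\sum_JZ_J .
\end{equation}
We claim that, with $C_\delta$ independent of $H$,
\begin{equation}\label{good}
Z_I\le C_\delta H^\delta\sum_JZ_J\qquad\text{if }\sigma\le\kappa\,\frac ab\ \text{ or }\ \sigma\ge\kappa^{-1}\frac ab .
\end{equation}

Let $t_I$ be the left endpoint of $I$ and put $\bar t=(t-t_I)/\sigma$. For $x\in\R^{k-1}$ we define $Q_x\in\cP_k$ as follows. If $\sigma\le\kappa a/b$, then $b<K$, because $b=K$ and $H\tau(a,b)\le\sigma\le1$ would force $\sigma\ge Ha/b$. In this case put
\[
Q_x(t)=\frac\sigma{\zeta_*}\sum_{j=1}^{k-1}x_j\frac{\bar t^{\,j+1}}{j+1}.
\]
If $\sigma\ge\kappa^{-1}a/b$, then $a\le\kappa K<a_1$, and we put
\[
Q_x(t)=\frac1{\eta_*}\sum_{j=1}^{k-1}x_j\bar t^{\,j}.
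\]
In both cases, for $t\in I$ and $(\eta,\zeta)\in\operatorname{supp}\hat\nu_t$, the linear form $x\mapsto\eta Q_x(t)+\zeta Q_x'(t)$ has coefficient vector $\mathbf m_{k-1}(\bar t)+O(\kappa)$. So for each $P$ the function $x\mapsto g_J(P+Q_x)$ has Fourier support within $O(\kappa)$ of the arc $\{\mathbf m_{k-1}(\bar t):t\in J\}$.

In both cases we also have, for $t\in I$,
\[
|Q_x(t)|\lesssim a|x|,\qquad|Q_x'(t)|\lesssim b|x|,\qquad|Q_x|\lesssim K^k|x|\le\kappa R|x| .
\]
Consequently, replacing $P$ by $P+Q_x$ changes each of $M_J$, $M_I$ and $\omega$ by a factor at most $C(1+\kappa|x|)^C$ in either direction. Here $C$ does not depend on $H$.

Let $\Psi$ be a Schwartz function on $\R^{k-1}$ with compact Fourier support and $|\Psi|\ge1$ on the unit ball. Put
\[
c_J(P)=\int_{\R^{k-1}}|\Psi(\kappa x)\,g_J(P+Q_x)|^{2n}\,dx ,
\]
and define $c_I$ in the same way. By \eqref{BDG}, \eqref{range}, H\"older's inequality and the identity $M_I=\sum_JM_J$,
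\[
c_I\lesssim_\delta H^\delta\Big(\sum_Jc_J^{1/n}\Big)^n\le H^\delta M_I^{n-1}\sum_Jc_JM_J^{1-n}.
\]
Multiply by $M_I^{1-n}\omega$ and integrate in $P$. The substitution $P\mapsto P-Q_x$ and the preceding paragraph show that
\[
\int c_JM_J^{1-n}\omega\approx\kappa^{1-k}Z_J,\qquad\int c_IM_I^{1-n}\omega\approx\kappa^{1-k}Z_I .
\]
This proves \eqref{good}.

\emph{Step 3. Iteration.}
Choose $H$ with $C_\delta\le H^\delta$. Split $[-2,2)$ into four unit intervals, and subdivide repeatedly until the length $\tau(a,b)\ge1/K$ is reached. The hypothesis of \eqref{good} fails in at most $2k+1$ of the subdivisions into $H$ parts. In these we use \eqref{triv}. The same trivial bound handles the first splitting and a possible last one into fewer than $H$ parts. The remaining steps cost at most $K^{2\delta}$ altogether. By \eqref{maj} and $n+1=r$,
\[
Z\lesssim_HK^{2\delta}\sum_{J\in\cD_{\tau(a,b)}}Z_J\lesssim_HK^{2\delta}Y .
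\]
Put $\theta=r/(2n)\in(\frac12,1]$. Then $|g|^r=(|g|^{2n}M^{1-n})^\theta(M^r)^{1-\theta}$. By H\"older's inequality and \eqref{maj},
\[
\int|g|^r\omega\lesssim_H(K^{2\delta}Y)^\theta X^{1-\theta}.
\]
Summing over the pieces $g$ gives $X\lesssim_H(\log K)^{2r}(K^{2\delta}Y)^\theta X^{1-\theta}$. Since $X$ is finite, $X\lesssim_H(\log K)^{4r}K^{2\delta}Y$. Thus $X\le K^{3\delta}Y$ for large $K$.
\end{proof}

\section{Rescaling and Reduction of Order}\label{S7}

\subsection{Rescaling}
We straighten one curve at a time and apply the two estimates for $\cP_k$ to its neighbors.

\begin{proof}[Proof of Lemma \ref{resc}]
Let $\mathbf z=(\sigma,\rho,\beta)$ and $\Delta=\Delta_k(\mathbf z)$. We first list the candidates for $\mathbf z'=(\sigma',\rho',\beta')$.
\begin{itemize}
\item If $\beta\sigma\le R$, put $D=L$. The only candidate is $(\sigma,\rho,K\beta)$. It is a state because $K\beta\sigma\le KR\le\rho$.
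\item If $\beta\sigma>R$, put $D=R$. The candidates are $(\tau(a,b)\sigma,\,a\beta\sigma,\,b\beta)$ with $(a,b)\in\Pi(\rho/(\beta\sigma))$. They are states because $1/K\le b\,\tau(a,b)\le a$.
\end{itemize}
In every case $\rho'\ge\rho$ and $\beta'\ge\beta$. The ratio $\Delta_k(\mathbf z')/\Delta$ equals $K$ or $b\,\tau(a,b)^{1-k}$, so it lies in $[K,K^k]$.

Fix $I\in\bI_\sigma$ meeting $[-1,1]$, with center $s_0$, and fix $\Gamma\in\cC$. The function
\[
\tilde h(s,y)=h\big(s_0+\sigma s,\ \Gamma(s_0+\sigma s)+y\big)
\]
is thin. For $P\in\cP_k$ put $P_I(s)=\beta\sigma P((s-s_0)/\sigma)$. If $\tilde e$ denotes the normalized energy of $\tilde h$, a change of variables gives
\[
e(s_0+\sigma\tilde J,\Gamma+P_I;\rho',\beta')=\sigma^2\,\tilde e(\tilde J,\beta\sigma P;\rho',\beta'\sigma)
\]
for every interval $\tilde J$ and all $\rho',\beta'$. Apply Lemma \ref{small} or Lemma \ref{kakeya} to $\tilde h$, with $\beta\sigma$ in place of $\beta$. We obtain
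\begin{multline}\label{frozen}
\int_{|P|\le D}e(I,\Gamma+P_I;\rho,\beta)^r\,dP\\
\le K^\delta\sum_{\mathbf z'}\sum_J\int e(J,\Gamma+P_I;\rho',\beta')^r\,(1+|P|/D)^{-N}dP .
\end{multline}
For each candidate $\mathbf z'$, the intervals $J$ lie in $3I$, have length $\approx\sigma'$ and have bounded overlap. They do not depend on $\Gamma$.

Let $\Gamma_P\in\cC$ be the curve with $j_{s_0}\Gamma_P=j_{s_0}(\Gamma+P_I)$. Since $|j_{s_0}P_I|\lesssim\Delta|P|$, \eqref{gron} gives
\begin{equation}\label{jets}
|j_s\Gamma_P-j_s\Gamma|\lesssim\Delta|P|\qquad\text{for }|s|\le5 .
\end{equation}
The function $\gamma=\Gamma_P-\Gamma-P_I$ has zero $k$-jet at $s_0$. By the differential equation and \eqref{jets}, $|\gamma^{(k+1)}|\lesssim\Delta|P|$. Since $\Delta\sigma^k=\beta\sigma$ and $\sigma\le1/D$, Taylor's theorem gives
\[
|\gamma'|\lesssim\beta|P|/D,\qquad|\gamma|\lesssim\rho|P|/D\qquad\text{on }3I .
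\]
By Lemma \ref{stab}, we may replace $\Gamma+P_I$ by $\Gamma_P$ on both sides of \eqref{frozen}, if we insert a constant and replace $N$ by $N-6r$.

Put $\Omega(\Gamma)=(1+|\Gamma|/\lambda)^{-N_k}$. By \eqref{jets} and $\Delta\le\lambda/D$, the ratio $\Omega(\Gamma)/\Omega(\Gamma_P)$ and its reciprocal are $O((1+|P|/D)^{N_k})$. Multiply the inequality by $\Omega(\Gamma)$ and integrate over $\cC$ in the coordinates $j_{s_0}\Gamma$. In these coordinates $\Gamma\mapsto\Gamma_P$ is a translation. With $N=6r+N_k+k+2$, the integration in $P$ then gives a factor $\approx D^{k+1}$ on each side. Therefore
\[
\int_\cC e(I,\Gamma;\rho,\beta)^r\,\Omega\,d\Gamma\lesssim K^\delta\sum_{\mathbf z'}\sum_J\int_\cC e(J,\Gamma;\rho',\beta')^r\,\Omega\,d\Gamma .
\]

Since $\beta'\sigma'\ge1$, Lemma \ref{basic}(c) replaces each $J$ by $O(1)$ members of $\bI_{\sigma'}$. As $I$ and $J$ vary, each member arises $O(1)$ times. Summing over $I$, we conclude that
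\[
S_\cC(\mathbf z)\lesssim K^\delta(\log K)^2\max_{\mathbf z'}S_\cC(\mathbf z'),
\]
with a constant independent of $K$. Take $\delta=\eps/2$ and $K$ large.
\end{proof}

\subsection{Reduction of order}

\begin{proof}[Proof of Lemma \ref{order}]
Fix $I\in\bI_\sigma$ meeting $[-1,1]$, with center $s_0$. For $\Gamma\in\cC$, let $Q\in\cP_{k-1}$ be its Taylor polynomial at $s_0$, and put $c=\Gamma^{(k)}(s_0)$ and $A=1+|\Gamma|/\lambda$. By \eqref{gron},
\[
d\Gamma\approx dQ\,dc,\qquad A\approx1+\frac{|Q|+|c|}\lambda,\qquad|\Gamma''|+|\Gamma^{(k)}|\lesssim A\lambda\ \text{ on }3I .
\]
The hypothesis says that $\beta\le\lambda\sigma^{k-1}\le L\beta$. Hence $|(\Gamma-Q)'|\lesssim_KA\beta$ and $|\Gamma-Q|\lesssim_KA\rho$ on $I$, and also $\beta\le\lambda\sigma$. Lemmas \ref{stab} and \ref{dens} give the two bounds
\[
e(I,\Gamma;\rho,\beta)\lesssim_KA^6e(I,Q;\rho,\beta),\qquad e(I,\Gamma;\rho,\beta)\lesssim A^6\,\frac\sigma\beta\,W_\lambda(h)^2 .
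\]
Since $p_k=p_{k-1}+k$, they combine to
\[
e(I,\Gamma;\rho,\beta)^{p_k/2}\lesssim_KA^{3p_k}\Big(\frac\sigma\beta\Big)^{k/2}W_\lambda(h)^k\,e(I,Q;\rho,\beta)^{p_{k-1}/2}.
\]
By the choice of $N_k$, we have $\int A^{3p_k-N_k}dc\lesssim\lambda(1+|Q|/\lambda)^{-N_{k-1}}$. Integrating and summing over $I$, we find
\[
S_\cC(\mathbf z)\lesssim_K\lambda\Big(\frac\sigma\beta\Big)^{k/2}W_\lambda(h)^k\,S_{\cP_{k-1}}(\mathbf z).
\]
The first claim follows, because $\lambda(\sigma/\beta)^{k/2}\le L(\beta\sigma)^{1-k/2}\le L$.

For the second claim, write the members of $\cP_1$ as $c+zs$. Sum over $I$ by Lemma \ref{basic}(b) and integrate in $c$, which produces a factor $O(\rho)$. Plancherel's theorem and $|\eta|\approx1$ then give
\begin{align*}
S_{\cP_1}(\mathbf z)&\lesssim\frac1\beta\iint\|h(\cdot,y+z\,\cdot)\|_{\R,\beta}^2\,dy\,dz\\
&\approx\frac1\beta\iiint\frac{|\hat h(\xi,\eta)|^2}{1+(\xi+z\eta)^2/\beta^2}\,dz\,d\xi\,d\eta\lesssim\|h\|_2^2 .\qedhere
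\end{align*}
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Appendix}

\subsection{Proof of Theorem \ref{T1}}\label{A1}
The part of $f$ with $|\eta|\lesssim1$ is mapped to a compactly supported function whose derivatives are all $O(\|f\|_p)$. Since $\nabla_uF\ne0$, integration by parts in $u$ shows that the Fourier transform of $\A_\lambda f$ is $O((\lambda+|\zeta|)^{-N}\|f\|_p)$ for every $N$, unless $|\zeta|\approx\lambda$. It therefore suffices to prove
\begin{equation}\label{two}
\lambda^{-\alpha_k(p,q)}\lesssim\|\A_\lambda\|_{L^p\to L^q}\lesssim\lambda^{-\alpha_k(p,q)+\eps}
\end{equation}
for large $\lambda$. We take the Littlewood--Paley cutoff to equal $1$ on $[0.9\lambda,1.1\lambda]$.

\emph{The upper bound.} With $p_0=1$, we claim that
\[
\|\A_\lambda\|_{L^{p_j}\to L^{p_j}}\lesssim\lambda^{-j/p_j+\eps},\qquad0\le j\le k .
\]
For $j=0$ this follows from $\nabla_uF\ne0$. For $j\ge1$, localize near $(u_0,s_0)$, use $j_{s_0}F(u,\cdot)$ as coordinates, and freeze the last $k-j$ of them. The remaining family has cinematic curvature of order $j$, uniformly in the frozen variables. For $j\ge2$ we apply Corollary \ref{crit}. For $j=1$ the condition is nonvanishing rotational curvature, and we use the classical gain of half a derivative on $L^2$ \cite[Chapter XI]{St}.

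We also have the trivial bounds $\|\A_\lambda\|_{L^\infty\to L^\infty}\lesssim1$ and $\|\A_\lambda\|_{L^1\to L^\infty}\lesssim\lambda$. The function $d_j$ is affine in $(1/p,1/q)$. At the three points
\[
(1/p_{j-1},1/p_{j-1}),\qquad(1/p_j,1/p_j),\qquad(1,0)
\]
it takes the values $(j-1)/p_{j-1}$, $j/p_j$ and $-1$. Interpolation gives the bound $\lambda^{-d_j+\eps}$ on the triangle with these vertices. In the same way we get $\lambda^{-d_\infty+\eps}$ on the triangle with vertices $(1/p_k,1/p_k)$, $(0,0)$ and $(1,0)$. These triangles cover the region $p\le q$.

\emph{The lower bound.} Suppose $\chi(u_0,s_0)\ne0$. Let $\psi$ be a Schwartz function with $\psi(0)=1$ and $\operatorname{supp}\hat\psi\subset[0.9,1.1]$. For small $\sigma$ put
\[
f(s,y)=\psi\big(\lambda(y-F(u_0,s))\big)\,\mathbf 1_{\{|s-s_0|\le\sigma\}} .
\]
Then $f=f_\lambda$ and $\|f\|_p\approx(\sigma/\lambda)^{1/p}$. For a small constant $c$, let $U$ be the set of $u$ near $u_0$ with
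\[
|\partial_s^iF(u,s_0)-\partial_s^iF(u_0,s_0)|\le c\min(1,\lambda^{-1}\sigma^{-i}),\qquad0\le i\le k .
\]
By \eqref{CC}, $|U|\approx\prod_{i=0}^k\min(1,\lambda^{-1}\sigma^{-i})$, and $|u-u_0|\lesssim c\min(1,\lambda^{-1}\sigma^{-k})$ on $U$. Taylor's theorem gives $|F(u,s)-F(u_0,s)|\lesssim c/\lambda$ for $u\in U$ and $|s-s_0|\le\sigma$. So $|\A f|\gtrsim\sigma$ on $U$, and
\begin{equation}\label{knapp}
\|\A_\lambda\|_{L^p\to L^q}\gtrsim\sigma\,|U|^{1/q}(\sigma/\lambda)^{-1/p}.
\end{equation}
If $\sigma=\lambda^{-1/j}$ with $1\le j\le k$, then $|U|\approx\lambda^{-(j+1)/2}$ and the right side is $\approx\lambda^{-d_j}$. If $\sigma$ is a small constant, it is $\approx\lambda^{-d_\infty}$. This proves \eqref{two}.

Finally, let $p=q$. For $p\ge p_k$ the two bounds show that $\alpha_k(p,p)=d_\infty=k/p$. For $p<p_k$ we have $d_k<k/p$. \qed

\subsection{Proof of Theorem \ref{T2}}
We prove a version that records the size of the determinant in \eqref{CC}.

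\begin{proposition}\label{fio}
Let $V\subset\R^{k+1}$ be bounded and open, let $I\subset[-1,1]$ be an open interval, and let $F$ be smooth on $V\times I$. Assume the following.
\begin{itemize}
\item[(i)] The functions $F(u,\cdot)$ and all their derivatives are bounded uniformly in $u$.
\item[(ii)] They are restrictions to $I$ of members of one $(k,1)$-family.
\item[(iii)] For some $s_0\in I$, the map $u\mapsto j_{s_0}F(u,\cdot)$ is injective, with Jacobian at least $\mathfrak d\in(0,1]$ in absolute value.
\end{itemize}
For $m\in C_c^\infty(\{\xi_1/\xi_2\in I,\ \frac12<\xi_2<2\})$ and $\lambda\ge1$ put
\[
T_\lambda g(u)=\int e^{i\xi_2F(u,\xi_1/\xi_2)}\,m(\xi/\lambda)\,\hat g(\xi)\,d\xi .
\]
Then, for $p_k\le p<\infty$,
\[
\|T_\lambda g\|_{L^p(V)}\le C\,\mathfrak d^{-1/p}\lambda^{\frac12-\frac kp+\eps}\|g\|_p .
\]
The constant depends only on $k,p,\eps,B,|V|$ and finitely many derivative bounds for $m$ and $F(u,\cdot)$.
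\end{proposition}

\begin{proof}
By (i) and integration by parts, the kernel of $T_\lambda$ is $O((\lambda|x|)^{-N})$ for large $|x|$. So we may assume that $f(x)=g(x/\lambda)$ is supported in a ball of radius $O(\lambda)$. Put
\[
h(s,y)=\int e^{i\eta y}\,m(\eta s,\eta)\,\hat f(\eta s,\eta)\,\eta\,d\eta .
\]
Then $h$ has unit frequency, $\|h\|_2\lesssim\|f\|_2$, and $T_\lambda g(u)=\int h(s,\lambda F(u,s))\,ds$. We claim that
\begin{equation}\label{Wf}
W_\lambda(h)^2\lesssim\lambda\log(2\lambda)\,\|f\|_\infty^2 .
\end{equation}

Consider $E(J,\ell;\rho,\beta)$ with $\rho=\lambda\tau^2\ge1$ and $\beta=\lambda\tau\ge1$, where $J\in\bI_\tau$ has center $t$ and meets $[-1,1]$. Translating $f$, we may assume $\ell=0$. Let $\varphi$ satisfy \eqref{test}, and let $\tilde\varphi$ be its Fourier transform in $y$. Then $\iint h\bar\varphi$ is a constant multiple of $\int f\bar w$, where
\[
\hat w(\xi)=\overline{m(\xi)}\;\tilde\varphi(\xi_1/\xi_2,\xi_2).
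\]
By \eqref{test}, the $L^2$ norms of $\tilde\varphi$, $\partial_s\tilde\varphi$ and $\partial_\eta\tilde\varphi$ are $O(1)$, $O(\beta)$ and $O(\rho)$. On the support of $\hat w$ we have $|(\partial_{\xi_2}+t\partial_{\xi_1})(\xi_1/\xi_2)|\lesssim\tau$. Since $\tau\beta=\rho$, Plancherel's theorem gives
\[
\int|w|^2\,\Theta\lesssim1,\qquad\Theta(x)=1+\frac{x_1^2}{\beta^2}+\frac{(x_2+tx_1)^2}{\rho^2}.
\]
The integral of $1/\Theta$ over any set of measure $O(\lambda^2)$ is $O(\beta\rho\log(2\lambda))$. By the Cauchy--Schwarz inequality and \eqref{dual}, $E(J,\ell;\rho,\beta)\lesssim\lambda^2\tau^3\log(2\lambda)\|f\|_\infty^2$. This is \eqref{Wf}.

As in the proof of Corollary \ref{crit}, the curves $\lambda F(u,\cdot)$ extend to members of a $(k,\lambda)$-family with $|\Gamma|\lesssim\lambda$. By (iii), $d\Gamma\gtrsim\mathfrak d\lambda^{k+1}du$. Theorem \ref{main} and $\|f\|_2=\lambda\|g\|_2$ give
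\[
\mathfrak d\lambda^{k+1}\|T_\lambda g\|_{L^p(V)}^p\lesssim\lambda^{2+\frac{p-2}2+\eps}\,\|g\|_2^2\,\|g\|_\infty^{p-2}.
\]
We pass to the strong type estimate as before.
\end{proof}

To prove Theorem \ref{T2}, decompose dyadically in $|\xi|$, localize in $u$ and in the direction of $\xi$, and rotate that direction to $(0,1)$. Put $F(u,s)=\phi(u,(s,1))$. It satisfies \eqref{CC}, since this condition is unchanged by reparametrizing $s$ and by multiplying $F$ by a nonvanishing function of $s$. Expanding the symbol in a Fourier series in $u$, we reduce to the operators $T_\lambda$ with $\mathfrak d\approx1$. This settles $p\ge p_k$.

Freezing parameters as in Section \ref{A1} gives the bound $\lambda^{1/2-j/p_j+\eps}$ on $L^{p_j}$ for $2\le j<k$. For $j=1$ the same bound is the $L^2$ boundedness of nondegenerate FIOs \cite[Chapter IX]{St}. Interpolation covers $2\le p\le p_k$.

For sharpness, choose $(u_0,s_0)$ at which the homogeneous symbol is nonzero and $\partial_s^2F\ne0$. This is possible because $\nabla_u\partial_s^2F\ne0$. Take nonzero nonnegative $\psi_1\in C_c^\infty((1,2))$ and $\psi_2\in C_c^\infty((-1,1))$, and put
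\[
\hat g(\xi)=e^{-i\phi(u_0,\xi)}\,\psi_1(\xi_2/\lambda)\,\psi_2\big((\xi_1/\xi_2-s_0)/\sigma\big).
\]
Then $\|g\|_2^2\approx\lambda^2\sigma$, and van der Corput's lemma in $s=\xi_1/\xi_2$ gives $\|g\|_\infty\lesssim\lambda^{3/2}$. Hence $\|g\|_p\lesssim\lambda^{3/2}(\sigma/\lambda)^{1/p}$. On the set $U$ of Section \ref{A1} we have $|\mathcal Fg|\gtrsim\lambda^2\sigma$. So $\|\mathcal Fg\|_p/\|g\|_p$ is at least a constant times $\lambda^{1/2}$ times the right side of \eqref{knapp} with $q=p$. The same choices of $\sigma$ finish the proof. \qed

\subsection{Proof of Corollary \ref{C1}}
The low frequency parts have integrable kernels and may be ignored. Both phases have the form $x\cdot\xi+\mathfrak q(\xi)^{1/2}$, with $\mathfrak q$ a positive definite quadratic form. The curvature condition says that the derivatives of the phase in the parameters, as functions of the angle $s$ of $\xi$, have nonvanishing Wronskian. It is invariant under linear changes of $\xi$, so we may check it at $\mathfrak q(\xi)=|\xi|^2$.

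When $t_1\ne t_2$, the parameters $(t,\theta)$ are local coordinates on the space of all forms. For $\mathcal V$ the derivatives therefore span the trigonometric polynomials of degree at most two, whose Wronskian is a nonzero constant. Theorem \ref{T2} with $k=4$ gives the claim for $\mathcal V$.

For $\mathcal U$ the linear change is diagonal, and the derivatives span $1,\cos s,\sin s,\cos2s$. Their Wronskian is a nonzero multiple of $\sin2s$. Away from the axes, Theorem \ref{T2} thus applies with $k=3$. In particular $\alpha\ge\max\{0,\frac12-\frac3p\}$ is necessary. The necessity of $\alpha\ge\frac14-\frac1p$ is shown in \cite[\S2.3]{LLO}. For $2\le p\le4$, any $\alpha>0$ suffices, by Theorem \ref{T2} with $k=2$ for each fixed ratio $t_1/t_2$. By interpolation, it remains to prove the bound $\lambda^{1/2-3/p+\eps}$ for $p\ge8$, at frequencies $|\xi|\approx\lambda$ close to an axis. By symmetry we take the positive $\xi_2$-axis.

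The sector $|\xi_1/\xi_2|\lesssim\lambda^{-1/2}$ contributes $O(1)$, since its kernel has bounded $L^1$ norm for each $t$. Split the rest smoothly into sectors $\sigma/4<|\xi_1/\xi_2|<\sigma$, where $\sigma$ is dyadic and $\lambda^{-1/2}\le\sigma\ll1$. We drop the cutoff in $x$. The operator norm is then invariant under linear changes of $\xi$ and under translations of $x$ that depend on $t$. Remove the term $t_2\xi_2$ from the phase and substitute $\xi=\sigma^{-2}(\sigma\xi_1',\xi_2')$. We obtain operators $T_{\lambda\sigma^2}$ with $1/4<|s|<1$ and
\begin{align*}
F(x,t,s)&=x_1s+x_2+\sigma^{-2}\Big(\sqrt{t_1^2\sigma^2s^2+t_2^2}-t_2\Big)\\
&=x_1s+x_2+c_1s^2+\sigma^2c_2s^4+O(\sigma^4).
\end{align*}
Here $c_1=t_1^2/(2t_2)$ and $c_2=-t_1^4/(8t_2^3)$ are coordinates on $(0,\infty)^2$, and the error bound holds for all derivatives as well. The convolution kernels decay rapidly outside a ball of radius $O(1)$, so we may restrict $x$ to a unit ball.

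The map
\[
t\mapsto(\partial_s^2F,\ \sigma^{-2}\partial_s^3F)=(2c_1,\,24c_2s)+O(\sigma^2)
\]
is a local diffeomorphism, uniformly for small $\sigma$. After splitting the range of $(t,s)$ into $O(1)$ pieces, we therefore have
\[
\partial_s^4F=\sigma^2\,\Psi_\sigma\big(s,\ \partial_s^2F,\ \sigma^{-2}\partial_s^3F\big),
\]
with $\Psi_\sigma$ bounded in $C^1(\R^3)$. The right side is Lipschitz in the jet, uniformly in $\sigma$. Thus the hypotheses of Proposition \ref{fio} hold with $k=3$, $B=O(1)$ and $\mathfrak d\approx\sigma^2$. The sector has norm
\[
\lesssim\sigma^{-2/p}(\lambda\sigma^2)^{\frac12-\frac3p+\eps}\le\sigma^{1-\frac8p}\lambda^{\frac12-\frac3p+\eps}.
\]
For $p\ge8$ the sum over $\sigma$ costs at most a factor $\log\lambda$. \qed

\begin{thebibliography}{99}

\bibitem{BHS} D. Beltran, J. Hickman and C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE 13 (2020), 403--433.

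\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.

\bibitem{CCGSYZ} A. Chang, M. Chen, S. Guo, M. Shen, T. Yang and J. Zahl, \emph{On planar Nikodym-type sets}, arXiv:2609.39217.

\bibitem{CGY} M. Chen, S. Guo and T. Yang, \emph{A multi-parameter cinematic curvature}, arXiv:2306.01606.

\bibitem{Dr} S. W. Drury, \emph{Restrictions of Fourier transforms to curves}, Ann. Inst. Fourier 35 (1985), 117--123.

\bibitem{GHLW} S. Gan, D. He, X. Li and S. Wu, \emph{On local smoothing estimates for wave equations}, preprint.

\bibitem{GMO} S. Gan, D. Maldague and C. Oh, \emph{Sharp local smoothing estimates for curve averages}, arXiv:2507.09696.

\bibitem{GLMX} C. Gao, B. Liu, C. Miao and Y. Xi, \emph{Square function estimates and local smoothing for Fourier integral operators}, arXiv:2010.14390.

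\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem{GM} L. Guth and D. Maldague, \emph{A sharp square function estimate for the moment curve in $\R^n$}, arXiv:2309.13759.

\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. 192 (2020), 551--581.

\bibitem{LLO} J. Lee, S. Lee and S. Oh, \emph{The elliptic maximal function}, arXiv:2305.16221.

\bibitem{Ma} D. Maldague, \emph{A sharp square function estimate for the moment curve in $\R^3$}, preprint, 2022.

\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. D. Sogge, \emph{Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates}, J. Amer. Math. Soc. 6 (1993), 65--130.

\bibitem{So} C. D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. 104 (1991), 349--376.

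\bibitem{St} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{Za} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv:2307.05894.

\end{thebibliography}

\end{document}
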